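# Nodal domain fluctuations – the width of the random wave peak

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of nodal domains of a random spherical harmonic of degree $\ell$, and prove that its variance lies between constant multiples of $\ell$ and $\ell^{5/2}$. The previous bounds were $\ell^{\sigma}$, with a small unspecified $\sigma>0$, and $\ell^{4-2/15}$; for planar waves the best upper exponent was $7/2$. We also prove that the order $\ell^2$ predicted by the percolation model is correct up to one logarithm, provided that large nodal lines obey a counting bound much weaker than that model suggests.

---

Counting nodal domains is a simple way of asking whether wave functions remember the classical dynamics. Blum, Gnutzmann and Smilansky [1] turned it into a criterion for quantum chaos. They found that the normalized count has a broad distribution in separable systems, and argued that in chaotic ones it collapses to a single peak. The chaotic half of their criterion rests on Berry's random wave model [2] and on a prediction for the variance of the count. That variance is the subject of this note.

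Let $\nu_n$ be the number of *nodal domains*, the components of $\{\Psi\ne0\}$, of the $n$'th real solution of
$$-\Delta\Psi=E\Psi \tag{1}$$
on a compact surface. Courant proved $\nu_n\le n$, and Pleijel improved this by a constant factor for large $n$ [3]. The variable studied in [1] is $\xi_n=\nu_n/n$. On the basis of simulations, and of the percolation model of Bogomolny and Schmit [4], it was predicted there that $\operatorname{var}(\nu_n)$ is proportional to $n$.

The standard rigorous setting is the sphere, where random waves are exact solutions of (1). Let $\Psi$ be a Gaussian spherical harmonic of degree $\ell$, so that $n\sim\ell^2$, and let $\nu$ be its nodal count. Nazarov and Sodin [5] proved that $\nu/\ell^2$ concentrates at a positive constant. They also obtained [5,6]
$$c\,\ell^{\sigma}\le\operatorname{var}(\nu)\le C\ell^{4-2/15} \tag{2}$$
for some small $\sigma>0$. For planar waves in a region of diameter $R$ wavelengths, Priya [7] proved the upper bound $R^{4-1/8}$. Beliaev, McAuley and Muirhead [8] lowered it to $R^{7/2}$. Their lower bounds of order $R^3$ [9] concern non-zero levels and exclude the nodal case.

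We shall prove two statements. The first is unconditional.

**Theorem A.** *There are constants $c,C>0$ such that, for all large $\ell$,*
$$c\,\ell\le\operatorname{var}(\nu)\le C\,\ell^{5/2}. \tag{3}$$

Thus the standard deviation of $\xi_n$ lies between the orders $n^{-3/4}$ and $n^{-3/8}$. The predicted order is $n^{-1/2}$.

From now on the sphere $S$ has radius $R=\sqrt{\ell(\ell+1)}$, so that $E=1$. A *loop* is a component of the nodal set on which $\nabla\Psi\neq0$. Almost surely, $\nu$ is one plus the number of loops. Let $M_r$ count the loops of diameter in $[r/2,2r]$ which meet a given disc $B(x,r)$, and consider the condition
$$\big(\mathbb E M_r^2\big)^{1/2}\le Cr^{\beta}\qquad\text{for all }\ell\text{ and all }r\ge1. \tag{4}$$
We show below that it holds with $\beta=1$. Its analogue in critical percolation holds with $\beta=0$.

**Theorem B.** *If (4) holds with some $0\le\beta<1/2$, then for all large $\ell$,*
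$$c\,\ell^2\le\operatorname{var}(\nu)\le C\,\ell^2\log\ell. \tag{5}$$

Several of our tools come from earlier work. The stability of loops, and the use of a model wave to force a local picture, are from [5]. Saddles with values close to zero were used to produce fluctuations in [6]. Our formula (13) is a one-point version of the pivotal formulas of [8,10], and we use it as in the variance inequalities of Cacoullos [11]. Chaos expansions of cluster counts were developed for the lattice free field in [12]. The absence of the second chaos is Berry's cancellation [13], treated for general functionals in [14]. What we add is a scale-by-scale expansion in partial waves which exploits isotropy, and a statistic which detects about $\ell$ reconnections at once.

We use the following notation. The space $\mathcal H$ of harmonics of degree $\ell$ is normed so that $\Psi$ is a standard Gaussian vector and $\Psi(x)=\langle\Psi,K_x\rangle$ with $\|K_x\|=1$. Then
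$$K(x,y)=\langle K_x,K_y\rangle=P_\ell\big(\cos(\operatorname{dist}(x,y)/R)\big).$$
We write $\Phi_x=(\Psi(x),\nabla\Psi(x))$, and $H_x$ for the Hessian. Since $\Psi(-x)=(-1)^\ell\Psi(x)$, the relevant distance is $D(x,y)=\min_\pm\operatorname{dist}(x,\pm y)$. The $L^2$ norm of a random variable is $\|\cdot\|_2$. Constants implied by $\lesssim$ do not depend on $\ell$ or on the parameters $m,r,\varepsilon,\delta$ below.

By elliptic estimates, each $C^k$ norm of $\Psi$ on a unit disc has moments of all orders bounded uniformly in $\ell$. This remains true if $\Psi$ is conditioned to be orthogonal to a subspace, since conditioning lowers variances.

(*i.*) **Overlaps of partial waves.** Let $e_j^x$, $|j|\le\ell$, be the orthonormal basis of waves with angular momentum $j$ about $x$. Let $\Pi_x^m$ be the projection onto $|j|\le m$, where $m\ge1$. Up to a phase, $\langle e_j^x,e_k^y\rangle$ is the Wigner function $d_{jk}(\theta)$ at $\theta=\operatorname{dist}(x,y)/R$. We claim that
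$$d_{jk}(\theta)^2\lesssim 1/D\qquad\text{if }|j|,|k|\le m,\quad D=D(x,y)\ge40m. \tag{6}$$

The function $U=\sqrt{\sin\theta}\,d_{jk}$ satisfies [15] $\int_0^\pi U^2=2/(2\ell+1)$ and
$$U''+QU=0,\qquad Q=(\ell+\tfrac12)^2-\frac{j^2+k^2-2jk\cos\theta-\frac14}{\sin^2\theta}.$$
The interval $\ell\sin\theta\ge10m$ contains the angle in (6) and also $[\pi/6,5\pi/6]$. On it, $Q\asymp\ell^2$ and $\int|Q'|/Q\lesssim1$. The energy $U'^2+QU^2$ has derivative $Q'U^2$, so it varies there by a bounded factor. Multiplying the equation by $U$ and a squared cutoff shows that the energy has integral $O(\ell)$ over $[\pi/3,2\pi/3]$. Hence $U^2\lesssim1/\ell$, which is (6).

Summing over indices gives, for all $x,y$ and $|j|\le m$,
$$\|\Pi_y^me_j^x\|^2\lesssim\min(1,m/D),\qquad \|\Pi_y^m\Pi_x^m\|^2\lesssim\min(1,m^2/D). \tag{7}$$

At bounded distances we use the planar limit. By Laplace's integral for $P_\ell$, the kernel $K$ agrees with $J_0(\operatorname{dist})$ up to $O(1/R)$, together with its derivatives. For fixed $j$, the wave $e^x_j$ tends in normal polar coordinates to $J_{|j|}(\rho)e^{ij\theta}$, again with derivatives.

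In the plane, *values and gradients at finitely many distinct points $z_i$ are linearly independent functionals on superpositions of plane waves*. Indeed, a relation would read $\sum_ip_i(\theta)e^{i(\cos\theta,\sin\theta)\cdot z_i}=0$, with trigonometric polynomials $p_i$. As $\operatorname{Im}\theta\to\infty$ with generic $\operatorname{Re}\theta$, the ratio of any two exponentials grows or decays doubly exponentially. Hence all $p_i$ vanish.

(*ii.*) **Counting loops with few partial waves.** A *local count* at $y$, of scale $r\ge1$, is a sum over loops $X=\sum_\gamma W(\gamma)$ with the following properties. The weight $W$ vanishes unless $\gamma\subset B(y,3r)$, satisfies $|W|\lesssim r^{-2}$, and has a bounded Lipschitz constant in the Hausdorff distance.

By the Faber–Krahn inequality every nodal domain has area at least $c$. So $B(y,3r)$ contains $O(r^2)$ loops, and $|X|\lesssim1$. We claim that
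$$\|X(\Psi)-X(\Pi_y^m\Psi)\|_2\lesssim e^{-cm}\qquad(m\ge100r). \tag{8}$$

We may assume $m<\ell$. A unit vector in the range of $1-\Pi^m_y$ vanishes at $y$ together with its first $m$ derivatives. By Bernstein's inequality, all its derivatives along great circles are bounded by $1$. On $B(y,5r)$ it is therefore at most $(5r)^{m+1}/(m+1)!\le e^{-m}$. It follows that $h=(1-\Pi_y^m)\Psi$ has variance at most $e^{-2m}$ there, and elliptic estimates give
$$\mathbb E\|h\|^2_{C^2(B(y,4r))}\lesssim r^2e^{-2m}. \tag{9}$$

Put $\tau=e^{-m/8}$. Outside an event of probability $O(r^2\tau^{1/2})$,
$$\|h\|_{C^1(B(y,4r))}\le\tau^4,\qquad\|\Psi\|_{C^2(B(y,5r))}\le\tau^{-1/4},\qquad \min_{B(y,4r)}\big(|\Psi|+|\nabla\Psi|\big)\ge\tau .$$
The first two statements follow from Markov's inequality. If the second holds and the third fails, then $|\Psi|+|\nabla\Psi|\lesssim\tau$ on a disc of radius $\tau^{5/4}$. The expected area of the set of such points in $B(y,5r)$ is $O(r^2\tau^3)$, which gives the stated probability.

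On the good event, the zeros of $\Psi-sh$, $0\le s\le1$, in $B(y,4r)$ are regular and move with speed at most $2\tau^3$. Each loop in $B(y,3r)$ at either end of this deformation is carried to a nearby loop at the other end. Thus $X$ changes by $O(r^2\tau^3)$, and (8) follows.

Now let $r_k=2^k$, $k\ge0$. Choose a Lipschitz partition of unity $\chi_k$ on $[0,\infty)$, with $\chi_0$ supported in $[0,2]$ and $\chi_k$ in $[r_k/2,2r_k]$ for $k\geq1$. Define
$$X_k(y)=\sum_\gamma\chi_k(\operatorname{diam}\gamma)\,\frac{(1-\operatorname{dist}(y,\gamma)/r_k)_+}{\int_S(1-\operatorname{dist}(z,\gamma)/r_k)_+\,dz}.$$
Only $r_k\le2\pi R$ occur. These are local counts, and under (4),
$$\nu-1=\sum_k\int_SX_k(y)\,dy,\qquad\|X_k(y)\|_2\lesssim r_k^{\beta-2}. \tag{10}$$

We check that (4) holds with $\beta=1$. Each loop counted by $M_r$ has length at least $r/2$ and lies in $B(x,3r)$. It therefore suffices that the nodal length in a unit disc have a bounded second moment.

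Along a great circle, $\Psi$ extends to complex arclength $s$ with $\mathbb E|\Psi(s)|^2\le e^{2|\operatorname{Im}s|}$. Jensen's formula bounds its number of zeros in $|s|\le1$ by $C\log(\max_{|s|\le2}|\Psi|/|\Psi(0)|)$, which has a bounded second moment. Crofton's formula transfers this bound to the length.

(*iii.*) **The upper bounds.** Expand $\nu$ in Wiener chaoses, that is, in Hermite polynomials of the coordinates of $\Psi$ [16]. Odd orders vanish because $\nu(-\Psi)=\nu(\Psi)$. The second order term is rotation invariant, so by irreducibility of $\mathcal H$ it is a multiple of $\|\Psi\|^2-\dim\mathcal H$. It vanishes because $\nu$ is independent of $\|\Psi\|$. Hence $\operatorname{var}(\nu)=\|\nu^{\ge4}\|_2^2$, where the superscript denotes projection onto orders at least $4$.

Let $F_x$ be a function of $\Pi_x^m\Psi$, and suppose that the family $(F_x)$ is covariant under all rotations. The component of $F_x$ of order $p$ corresponds to a tensor $f_x\in(\Pi_x^m\mathcal H)^{\otimes p}$, and covariances correspond to inner products. Dropping the index $m$, we have
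$$\langle f_x,f_y\rangle=\big\langle(\Pi_y\otimes1^{\otimes(p-1)})f_x,\ (1\otimes\Pi_x^{\otimes(p-1)})f_y\big\rangle .$$
The first factor has squared norm $\langle f_x,(\Pi_x\Pi_y\Pi_x\otimes1^{\otimes(p-1)})f_x\rangle$.

Since $f_x$ is invariant under rotations about $x$, we may average $\Pi_x\Pi_y\Pi_x$ over these rotations. This leaves only its diagonal entries $\|\Pi_ye_j^x\|^2$, which are $O(m/D)$ by (7). The same argument applies to one slot of the second factor. Each of its other $p-2$ projections contributes at most $\|\Pi_x\Pi_y\|\le1$. For $p\ge4$ we keep two of these, and sum over $p$:
$$\big|\mathbb E\,F_x^{\ge4}F_y^{\ge4}\big|\lesssim\frac mD\,\min\Big(1,\frac{m^2}D\Big)\|F_x\|_2^2 .$$
Integration gives
$$\Big\|\int_SF_y^{\ge4}dy\Big\|_2^2\lesssim R^2I(m)\|F_x\|^2_2,\qquad I(m)=m\int_0^{2R}\min\Big(1,\frac{m^2}D\Big)dD. \tag{11}$$
Here $I(2m)\le8I(m)$ and $I(m)\le2mR$. For $m^2\le R$ we have $I(m)=m^3\log(2eR/m^2)$.

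Write $X_k(y)$ as the telescoping sum of its values at $\Pi_y^{m_i}\Psi$, where $m_i=100\cdot2^ir_k$ and $i\ge0$. By (8) and (10), the first term has norm $O(r_k^{\beta-2})$ and the increments have norms $O(e^{-cm_i})$. Applying (11) to each term yields
$$\frac{\sqrt{\operatorname{var}(\nu)}}{R}\lesssim\sum_kr_k^{\beta-2}\sqrt{I(r_k)}\lesssim\sum_{r_k\le\sqrt R}r_k^{\beta-1/2}\sqrt{\log\frac{2eR}{r_k^2}}+\sqrt R\sum_{r_k>\sqrt R}r_k^{\beta-3/2}. \tag{12}$$
The right side is $O(R^{1/4})$ for $\beta=1$, and $O(\sqrt{\log R})$ for $\beta<1/2$. This proves the upper bounds in (3) and (5).

(*iv.*) **Reconnections.** Fix $z\in S$, and let $S_z$ be the hemisphere centred at $z$. Let $F$ be either $\nu$ or $N_s$, the number of loops contained in $B(z,s)\cup B(-z,s)$, with $1\le s\le R/2$.

The count $\nu$ is locally constant off the set $\Sigma\subset\mathcal H$ of waves with a singular zero. This set is the projection of the manifold $\{(y,\Psi):y\in S_z,\ \Phi_y=0\}$. Tangent vectors to that manifold satisfy $\dot\Psi(y)=0$ and $\nabla\dot\Psi(y)=-H_y\dot y$. Each component of $\nabla\Psi(y)$ has variance $1/2$, so the projection has Jacobian $2|\det H_y|$. Where this is non-zero, the image has unit normal $K_y$.

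Sheets belonging to $y'\neq\pm y$ are transversal, because $|K(y,y')|<1$. Hence almost every wave in $\Sigma$ has exactly one pair $\pm y$ of singular zeros, and they are non-degenerate. They are saddles, since $\operatorname{tr}H_y=-\Psi(y)=0$.

Let $[F]_y$ be the jump of $F$ as $\Sigma$ is crossed in the direction $K_y$. Each of the two reconnections changes the count by at most one, so $|[F]_y|\le2$.

Write $t=\Psi(x)$, and let $\partial_t$ be the derivative along $K_x$. Let $u$ be smooth on $\mathcal H$, with $u$ and $\partial_tu$ bounded. Apply the divergence theorem with Gaussian weight on each of the finitely many semi-algebraic regions where $F$ is constant. This gives
$$\mathbb E\big[F\,(tu-\partial_tu)\big]=\kappa\int_{S_z}K(x,y)\,\mathbb E_y\big[[F]_y\,|\det H_y|\,u\big]\,dy+\mathcal B. \tag{13}$$
Here $\kappa=2(2\pi)^{-3/2}$, and $\mathbb P_y,\mathbb E_y$ refer to conditioning on $\Phi_y=0$.

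For $F=\nu$ we have $\mathcal B=0$. The count $N_s$ also jumps, by at most $2$, when a nodal line becomes tangent to $\partial B(z,s)$. The same computation on that circle gives
$$\mathcal B=\kappa'\int_{\partial B(z,s)}K(x,y)\,\mathbb E'_y\big[[F]_y\,|\Psi''(y)|\,u\big]\,dy .$$
The derivatives here are taken along the circle, $\mathbb P_y',\mathbb E'_y$ refer to conditioning on $\Psi(y)=\Psi'(y)=0$, and $\kappa'$ is an absolute constant.

In general the sign of $[F]_y$ depends on the distant course of the nodal lines. It is fixed locally if the saddle has a *positive lobe*, meaning that the two branches bounding one positive sector join inside $B(y,8)$. The lobe is a separate loop on the negative side of $\Sigma$, and merges with another line on the positive side. The mirror event occurs at $-y$. Hence $[\nu]_y=-2$, and $[N_s]_y=-2$ if $B(y,8)\subset B(z,s)$.

To construct a lobe, start from the planar wave $\sin(x_1/\sqrt2)\sin(x_2/\sqrt2)$ and its positive cell $(0,\sqrt2\pi)^2$. By (*i.*), there is a real wave which vanishes with its gradient at $0$ and equals $-1$ at the other three corners. Adding a small positive multiple of it cuts the cell off at those corners.

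The resulting wave $\varphi$ has a positive lobe at $0$, and its Hessian there has eigenvalues close to $\pm1/2$. The saddle is non-degenerate and the rest of the lobe is regular. So there is $\tau_0>0$ with the following property: a function which vanishes with its gradient at $0$, and is within $3\tau_0$ of a rotation of $\varphi$ in $C^2(B(0,8))$, has a positive lobe and satisfies $\|H_0^{-1}\|\le4$.

Fix $m_0$ so large that two conditions hold. The Bessel series of $\varphi$, cut at $|j|\le m_0$, is within $\tau_0$ of $\varphi$. And, by (9), the norm of $(1-\Pi_y^{m_0})\Psi$ in $C^2(B(y,8))$ is at most $\tau_0$ with probability at least $0.9$.

Let $a_y$ be the vector of coefficients of $\Psi$ with $2\le|j|\le m_0$ about $y$. Choose a smooth rotation invariant function $b\ge0$, not identically zero, supported in a small neighbourhood of the rotation orbit of the coefficients of $\varphi$. For large $\ell$, the conditions $\Phi_y=0$ and $b(a_y)\neq0$ place $\Pi_y^{m_0}\Psi$ within $2\tau_0$ of a rotation of $\varphi$. In particular they imply $\|H_y^{-1}\|\le4$. The remainder $(1-\Pi_y^{m_0})\Psi$ is independent of $\Pi_y^{m_0}\Psi$, so
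$$\mathbb E_y\big[[F]_y\,b(a_y)\big]\le(-2\cdot0.9+2\cdot0.1)\,\mathbb E\,b(a_y)=:-c_0<0. \tag{14}$$
For $F=N_s$ this requires $B(y,8)\subset B(z,s)$.

(*v.*) **A statistic which detects lobes.** Fix an integer $q\ge10$. Choose a smooth, compactly supported function $\alpha$, equal to $1$ on $[-2,2]$, with $\int s^j\alpha(s)\,ds=0$ for $0\le j<q$. Choose a smooth radial function $\zeta$, supported in the unit disc, with integral $1$. For small $\varepsilon\ge R^{-2}$, and with $t=\Psi(x)$, put
$$u_x=\alpha\Big(\frac t\varepsilon\Big)e^{t^2/2}\,\zeta\Big(\frac{\nabla\Psi(x)}{\sqrt\varepsilon}\Big)\,b(a_x),\qquad g_x=tu_x-\partial_tu_x .$$
Thus $g_x$ is obtained from $u_x$ by replacing $\alpha$ with $-\alpha'/\varepsilon$. We have $\mathbb Eg_x=0$, $|u_x|\lesssim1$ and $|g_x|\lesssim1/\varepsilon$. Both functions vanish outside the event
$$A_x=\{|\Psi(x)|\le C\varepsilon,\ |\nabla\Psi(x)|\le\sqrt\varepsilon,\ \|H_x^{-1}\|\le5\}.$$
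This event has probability $O(\varepsilon^2)$, so $\|g_x\|_2\lesssim1$.

The vanishing moments of $\alpha$ suppress distant correlations. Let $Y\subset\mathcal H$ be a subspace whose projection $P_Y$ satisfies $\|P_Y\Pi_x^{m_0}\|\le\rho\le1/4$. Then
$$\|\mathbb E[u_x\,|\,P_Y\Psi]\|_2+\|\mathbb E[g_x\,|\,P_Y\Psi]\|_2\lesssim(\varepsilon\rho)^q. \tag{15}$$

To prove this, condition also on $\nabla\Psi(x)$ and $a_x$. The projection of $K_x$ onto the enlarged subspace has norm at most $2\rho$. So $t$ is conditionally Gaussian, with variance in $[1-4\rho^2,1]$, and its mean $\mu$ is a centred Gaussian of variance at most $4\rho^2$.

Multiply the conditional density of $t$ by $e^{t^2/2}$. The product is the exponential of a quadratic, and is bounded on $|t|\le1$. The first two derivatives of that quadratic are $O(|\mu|+\rho^2)$ and $O(\rho^2)$ there. Hence the $q$'th derivative of the product is $O((|\mu|+\rho)^q)$. Its Taylor polynomial of degree $q-1$ is annihilated by $\alpha(t/\varepsilon)$ and $\alpha'(t/\varepsilon)$, and the remainder gives (15). The proof is unchanged if $\Psi$ has been conditioned to be orthogonal to a subspace of $Y$.

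For nearby points we bound probabilities instead. Put $\Lambda=\varepsilon^{-1/8}$. Let $\mathbb Q$ be any of $\mathbb P,\mathbb P_y,\mathbb P_y'$. In the last two cases, restrict $x$ and $x'$ by $D(\cdot,y)\ge\Lambda$. Then $\mathbb Q(A_x)\lesssim\varepsilon^2$ by (7), and we claim that
$$\mathbb Q(A_x\cap A_{x'})\lesssim\varepsilon^{15/4}\quad\text{if }D(x,x')\ge20\sqrt\varepsilon . \tag{16}$$
Without the restriction by $\Lambda$, we also claim that
$$\mathbb P_y(A_x)\lesssim\varepsilon^{7/4}\quad\text{if }D(x,y)\ge20\sqrt\varepsilon . \tag{17}$$

In the plane, the covariance determinant of $(\Phi_x,\Phi_{x'})$ is analytic in the distance $D$, and positive for $D>0$ by (*i.*). At bounded distances its smallest eigenvalue is therefore at least a constant times a fixed power of $D$. The spherical matrix differs from it by $O(1/R)=O(\sqrt\varepsilon)$, and at large distances (7) applies. So there is a fixed $\eta>0$ such that the smallest eigenvalue is at least $\varepsilon^{1/16}$ whenever $D\ge\varepsilon^\eta$.

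Passing to $\mathbb Q$ changes this matrix by $O(1/\Lambda)$, which is negligible. The joint density, and the conditional density of $\Phi_x$ given $\Phi_y=0$, are thus $O(\varepsilon^{-1/4})$. This proves (16) and (17) for $D\ge\varepsilon^\eta$.

Suppose instead that $20\sqrt\varepsilon\le D\le\varepsilon^\eta$. On the events in question both gradients are at most $\sqrt\varepsilon$, and $\|H_x^{-1}\|\le5$. Taylor's formula gives
$$D/5\le2\sqrt\varepsilon+CD^2\|\Psi\|_{C^3(B(x,1))}.$$
The $C^3$ norm must then exceed $c\varepsilon^{-\eta}$, and the probability of this is smaller than any power of $\varepsilon$. This completes the proof of both claims.

It follows that
$$\int_{D(x,x')\le\Lambda}\mathbb Q(A_x\cap A_{x'})\,dx'\lesssim\varepsilon\cdot\varepsilon^2+\Lambda^2\varepsilon^{15/4}\lesssim\varepsilon^3. \tag{18}$$
For $D(x,x')\ge\Lambda$, the bounds (15) and (7) give $|\mathbb Eg_xg_{x'}|\lesssim\varepsilon^qD^{-q/2}$. Hence $\int_S|\mathbb Eg_xg_{x'}|\,dx'\lesssim\varepsilon$, and for every measurable $T\subset S$,
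$$\Big\|\int_Tg_x\,dx\Big\|_2^2\lesssim\varepsilon\,\operatorname{area}(T). \tag{19}$$

(*vi.*) **The unconditional lower bound.** Let $r=\delta/\varepsilon\le R/10$, where $\delta$ is a small constant and $\varepsilon$ is small in terms of $\delta$. This ensures $\varepsilon\ge R^{-2}$ and $r\ge\Lambda$. Put $G=\int_{B(z,r)}g_x\,dx$. We claim that
$$\mathbb E[FG]\le-c\,\varepsilon r^2 \tag{20}$$
for $F=N_s$ with $2r\le s\le3r$, and also for $F=\nu$ if $r=R/10$.

Integrate (13), with $u=u_x$, over $x\in B(z,r)$. In both cases $[F]_y$ vanishes outside a fixed set of area $O(r^2)$. For each $y$ we split the $x$ integral into three ranges.

*First, let $D(x,y)\le20\sqrt\varepsilon$.* Write $x=\exp_y(\sqrt\varepsilon\,v)$. Under $\mathbb P_y$, with errors $O(\sqrt\varepsilon)$ in every $L^p$,
$$\Psi(x)/\varepsilon\approx\tfrac12v\cdot H_yv,\qquad\nabla\Psi(x)/\sqrt\varepsilon\approx H_yv,\qquad b(a_x)\approx b(a_y).$$
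The last relation holds because the rotation along the geodesic from $y$ to $x$ differs from the identity on $\mathcal H$ by at most $\operatorname{dist}(x,y)$.

If $b(a_y)\zeta(H_yv)\neq0$, then $|H_yv|\le1$ and $|v|\le4$, so $\alpha(\frac12v\cdot H_yv)=1$. Moreover $|\det H_y|\int\zeta(H_yv)\,dv=1$ and $K(x,y)=1+O(\varepsilon)$. For $y\in B(z,r-1)$, this range therefore contributes
$$\varepsilon\,\mathbb E_y\big[[F]_yb(a_y)\big]+O(\varepsilon^{3/2})\le-c_0\varepsilon/2,$$
by (14). It contributes $O(\varepsilon)$ for $y$ within distance $1$ of $\partial B(z,r)$, and nothing for other $y$.

*Second, let $20\sqrt\varepsilon<D(x,y)<\Lambda$.* By (17) and Hölder's inequality, the contribution is $O(\Lambda^2(\varepsilon^{7/4})^{6/7})=O(\varepsilon^{5/4})$.

*Third, let $x$ lie in $T_y=\{x\in B(z,r):D(x,y)\ge\Lambda\}$.* For $x,x'\in T_y$ with $D(x,x')\ge\Lambda$, apply (15) with $Y=\Pi^{m_0}_{x'}\mathcal H+\Pi_y^{m_0}\mathcal H$. By (7), the three subspaces attached to $x,x',y$ are nearly orthogonal, so $|\mathbb E_yu_xu_{x'}|\lesssim\varepsilon^q$. Together with (18), this gives
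$$\int_{T_y}|\mathbb E_yu_xu_{x'}|\,dx'\lesssim\varepsilon^3+r^2\varepsilon^q\lesssim\varepsilon^3 .$$
Since $K(x,y)^2\lesssim1/(1+D)$ by (7), Schur's test yields
$$\mathbb E_y\Big(\int_{T_y}K(x,y)u_x\,dx\Big)^2\lesssim\varepsilon^3\int_{B(z,r)}K(x,y)^2dx\lesssim\varepsilon^3r=\delta\varepsilon^2. \tag{21}$$
By Cauchy–Schwarz, this range contributes $O(\sqrt\delta\,\varepsilon)$. Only the bound $|[F]_y|\le2$ is used here, so no information on long nodal lines is needed. The estimate (21) holds equally under $\mathbb P_y'$, and so the boundary term is $O(\varepsilon r)$ in total.

Collecting terms,
$$\mathbb E[FG]\le-c_1\varepsilon r^2+C\big(\varepsilon r+\varepsilon^{5/4}r^2+\sqrt\delta\,\varepsilon r^2\big).$$
Fixing $\delta$ small and then taking $\varepsilon$ small proves (20).

Now take $r=R/10$ and $F=\nu$. Since $\mathbb EG=0$, (19) and (20) give
$$\operatorname{var}(\nu)\ge\frac{(\mathbb E[\nu G])^2}{\mathbb EG^2}\gtrsim\varepsilon r^2=\frac{\delta R}{10}.$$
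This completes the proof of Theorem A.

(*vii.*) **The lower bound of order $\ell^2$.** Assume (4) with $\beta<1/2$. Choose $\lambda>0$ with $\beta+4\lambda<1/2$, and take $q\ge20(1+\lambda)/\lambda$ in (*v.*). Fix $\delta$ as in (*vi.*). We shall show that (20) holds for $F=\nu$ with a large *fixed* $r=\delta/\varepsilon$, uniformly in $R\ge10r$.

The average $\bar N=r^{-1}\int_{2r}^{3r}N_s\,ds$ satisfies (20). It equals $\sum_\gamma\omega(\gamma)$, where $\omega$ is a Lipschitz function of $\max_{x\in\gamma}D(x,z)$, equal to $1$ below $2r$ and to $0$ above $3r$. Inserting the factor $1-\omega(\gamma)$ into $X_k$ defines local counts $X_k'$, with $0\le X_k'\le X_k$. Then
$$\mathbb E[(\nu-\bar N)G]=\sum_k\int_Sdy\int_{B(z,r)}dx\ \mathbb E[X'_k(y)\,g_x]. \tag{22}$$
If $r_k$ and $D=D(x,y)$ are both below $r/4$, then $\omega=1$ on every loop counted by $X_k(y)$, and the integrand vanishes. We divide the remaining terms into three classes.

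*Terms with $D\ge r_k^{1+\lambda}$.* Here $D\ge r/4$. Take $m=\lceil100D^{1/(1+\lambda)}\rceil$. By the first bound in (7),
$$\|\Pi_y^m\Pi_x^{m_0}\|\lesssim(m/D)^{1/2}\lesssim D^{-\lambda/(2+2\lambda)}.$$
Then (8) and (15) give $|\mathbb E[X_k'(y)g_x]|\lesssim D^{-10}$. At most $O(\log D)$ values of $k$ occur for a given $D$, so these terms total $O(r^{-5})$.

*Terms with $D<r_k^{1+\lambda}$ and $r_k\le12r$.* Here $r_k^{1+\lambda}\ge r/4$, so $r_k\gtrsim r^{1-\lambda}$. The point $y$ ranges over an area $O(r^{2+2\lambda})$. For each $y$, (10) and (19) bound the $x$ integral by $Cr_k^{\beta-2}\sqrt\varepsilon\,r$. These terms total $O(\sqrt\varepsilon\,r^{1+\beta+4\lambda})$.

*Terms with $D<r_k^{1+\lambda}$ and $r_k>12r$.* The loops now have diameter above $6r$, so $X_k'=X_k$. By rotation invariance, $\mathbb E[X_k(y)g_x]$ depends only on $\operatorname{dist}(x,y)$. Its integral over $y$ at fixed $x$ therefore equals its integral over all $x\in S$ with $D<r_k^{1+\lambda}$ at fixed $y$. By (10) and (19), this is $O(r_k^{\beta-2}\sqrt\varepsilon\,r_k^{1+\lambda})$. Summing over $k$ and integrating over $B(z,r)$ gives $O(\sqrt\varepsilon\,r^{1+\beta+\lambda})$.

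As $r\to\infty$, all three totals are negligible compared with $\varepsilon r^2=\sqrt{\delta\varepsilon}\,r^{3/2}$. We may therefore fix $r$, and with it $\varepsilon$, so that $\mathbb E[\nu G]\le-c\varepsilon r^2$ for all large $\ell$.

The number $\mathbb E[\nu g_x]$ does not depend on $x$, so it is at most $-c'\varepsilon$. Testing $\nu$ against $\int_Sg_x\,dx$, and using (19) with $T=S$, we obtain
$$\operatorname{var}(\nu)\gtrsim\frac{(\varepsilon R^2)^2}{\varepsilon R^2}=\varepsilon R^2 .$$
Since $\varepsilon$ is now fixed, Theorem B is proved.

In conclusion, the variance of the nodal count of random waves on the sphere lies between the orders $n^{1/2}$ and $n^{5/4}$. The linear law predicted in [1,4] follows, up to one logarithm, from condition (4) with any $\beta<1/2$. We have proved that condition only for $\beta=1$, so the unconditional linear law remains open. We also leave open whether the logarithm in (5) is really present, as it is for the nodal length [13]. For individual chaotic billiards, the relevance of these results still depends on Berry's conjecture.
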